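\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Ring and knot singularities for the Einstein--Euler system]{Finite-time formation of locally naked ring and knot singularities for the Einstein--Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

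\begin{abstract}
We construct smooth asymptotically flat solutions of the Einstein--Euler system with $p=\kappa\rho$, $0<\kappa\le 1/3$, whose density and curvature become infinite exactly on a prescribed knot or link. No symmetry is assumed, the mass is arbitrarily small, and the singularity is visible up to any prescribed distance in a region free of trapped surfaces. Thus pressure does not prevent the collapse of an isolated fluid to a one dimensional naked singularity.
\end{abstract}
\maketitle

\section{Introduction}
We consider a self-gravitating perfect fluid in $3+1$ dimensions, governed by
\begin{align}\label{EE}
\begin{cases}
\Ric(g)-\frac12\,\mathrm{Scal}(g)\,g=\mathbf T,\qquad \dv_g\mathbf T=0,\\
\mathbf T=(\rho+p)\,u\otimes u+p\,g,\qquad g(u,u)=-1,\qquad p=\kappa\rho.
\end{cases}
\end{align}
Here $g$ is the spacetime metric, $\rho$ the energy density and $u$ the four-velocity. The speed of sound is $\sqrt\kappa$, and $\kappa=1/3$ describes radiation. A singularity that develops from regular data is \emph{locally naked} if light escapes from it to regular observers, and \emph{globally naked} if this light reaches null infinity.

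Thorne \cite{Th} observed that no horizon forms in the collapse of an infinite cylinder. This led him to the \emph{hoop conjecture}, according to which a black hole forms only when matter is compressed in all three directions. It also raised the following question, reviewed in \cite[Section 4]{Wa}: can a fluid of finite mass collapse to a naked singularity on a line or a ring? Our aim is to answer this question, in the local sense, for fluids whose pressure is comparable to their density.

The evidence so far has been divided. Spindle singularities occur for shells of null dust \cite{BIL}. Shapiro and Teukolsky \cite{ST} found them numerically for collisionless matter, with no apparent horizon on their time slices. However, the absence of trapped surfaces before the singular time does not show that a singularity is naked \cite{WI}. In the opposite direction, rotation halts the collapse of a cylindrical dust shell \cite{AT}, and Piran \cite{Pi} observed pressure bounces for gas cylinders. Nakao and Morisawa \cite{NM} argued, on the basis of a high-speed approximation, that cylindrical collapse should not produce a singularity when $p/\rho$ is bounded below.

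Rigorous constructions of naked singularities are due to Christodoulou for dust and for scalar fields \cite{C1,C2}, and to Rodnianski and Shlapentokh-Rothman in vacuum \cite{RS}. For \eqref{EE}, Guo, Had\v zi\'c and Jang \cite{GHJ} constructed the spherically symmetric solutions predicted by Ori and Piran \cite{OP}, for small $\kappa$; see \cite{LLZ} for their instability. In all these examples the singularity starts at one point. The shell crossings of \cite{YSM} occur on spheres, but they require bounded pressure.

In flat spacetime, Shao, Wei and Zhang \cite{SWZ1} constructed relativistic counterparts of the smooth implosions of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Yang \cite{Ya} has conjectured that visible singularities in stellar collapse are driven by flat fluid dynamics of this kind. For the nonrelativistic Euler equations without gravity, Chen \cite{Ch} placed a planar implosion on a circle by means of axial symmetry. The idea of treating the curvature of the singular set as a lower order term goes back at least to Rapha\"el \cite{Ra}.

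\smallskip
\noindent\underline{The setting:} Let $\Gamma\subset\R^3$ be a finite union of disjoint smooth embedded closed curves, identified with $\{0\}\times\Gamma\subset\R^{1+3}$. We denote by $\eta$ the Minkowski metric and by $J^+$ the causal future, and we write
\[
r=\operatorname{dist}(x,\Gamma),\qquad R=\sqrt{t^2+r^2},\qquad \langle x\rangle=\sqrt{1+|x|^2}.
\]
Let $\varrho_0(t,r)$ be the density of the planar implosion of \cite{SWZ1}. It is positive and homogeneous of degree $-a$, and we will check that $0<a<1/2$. We prove the following.

\begin{theorem}\label{main}
Let $0<\kappa\le1/3$, let $\Gamma$ be as above and let $L\ge1$. There are $T,C,\eps_0>0$ such that for every $0<\eps<\eps_0$ there is a $C^1$ Lorentzian metric $g$ on $[-T,L)\times\R^3$ with
\begin{align}\label{small}
\langle x\rangle|g-\eta|+\langle x\rangle^2|\partial g|\le C\eps,
\end{align}
for which $\cM=([-T,L)\times\R^3)\setminus J^+(\Gamma)$ has the following properties.
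\begin{itemize}
\item[(i)] On $\cM$ the metric is smooth and solves \eqref{EE}, with smooth $\rho>0$ and $u$. The slice $\{t=-T\}$ is a Cauchy surface of $\cM$. On it,
\[
|\partial^\alpha(g-\eta)|\le C_\alpha\eps\langle x\rangle^{-1-|\alpha|},\qquad |\partial^\alpha\rho|\le C_\alpha\eps\langle x\rangle^{-4-|\alpha|}\qquad\text{for all }\alpha.
\]
In particular the data are smooth and asymptotically flat, with ADM mass $O(\eps)$.
\item[(ii)] In $\cM\cap\{R\le1\}$ we have $C^{-1}\eps R^{-a}\le\rho\le C\eps R^{-a}$. Hence $\Ric_{\mu\nu}\Ric^{\mu\nu}=(1+3\kappa^2)\rho^2$ blows up at every point of $\Gamma$. For $t\le0$ and $R\to0$,
\[
\rho=\eps\varrho_0(t,r)\big(1+O(R^{1/2})\big).
\]
\item[(iii)] No closed spacelike surface in $\cM$ has both future null expansions everywhere nonpositive.
\item[(iv)] The set $\partial J^+(\Gamma)$ is a Cauchy horizon. Every future directed timelike curve in $\cM$ that tends to it has unbounded curvature in its past, and has no endpoint in the maximal development of the data. An observer at a fixed $x$ with $r(x)\le L/2$ reaches this horizon at time $(1+O(\eps))\,r(x)$.
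\end{itemize}
\end{theorem}

To our knowledge these are the first solutions of \eqref{EE} that form a one dimensional curvature singularity from smooth asymptotically flat data, even when $\Gamma$ is a round circle. One can arrange that $\text{mass}\ll\operatorname{diam}\Gamma\ll L$, which is the regime where the hoop conjecture predicts no horizon.

The theorem has three limitations. First, $L$ is arbitrary but finite and $\eps_0$ depends on it; we do not prove global nakedness. Second, the singularity is weak: it is driven by the fluid, and no mass concentrates on $\Gamma$. Third, the data are special and we make no claim of stability; compare \cite{CRS}. In particular the theorem does not contradict cosmic censorship for generic data.

From \cite{SWZ2}, which treats radial point blow-up for a semilinear wave equation, we take the use of a complex degree of homogeneity to invert the linearized fluid operator. As in \cite{KST,SWZ2}, we correct a very accurate approximation by solving backward in time. Three further ingredients are needed here:
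\begin{itemize}
\item In Section \ref{secCorr} we solve the full Einstein equations to infinite order along an arbitrary curve. The obstructions to the gauge condition are polynomials, and they can always be removed.
\item In Section \ref{secGlue} we connect the implosion to a fluid at rest through a slowly varying family of self-similar flows. This keeps shocks out of the exterior of the light cone of $\Gamma$.
\item In Section \ref{secOuter} we continue the solution up to the Cauchy horizon, with a metric that is only controlled slightly above $H^{5/2}$. We recover a derivative for the fluid from the fact that sound is slower than light, in the spirit of the nonresonant smoothing of \cite{BGP}.
\end{itemize}
The remaining sections are as follows. Section \ref{secFirst} describes the planar profile, Section \ref{secInner} constructs the solution for $t\le0$, and Section \ref{secProof} completes the proof.

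\section{The first approximation $\varphi_0$}\label{secFirst}
Until Section \ref{secMulti} we assume that $\Gamma$ is connected. By scaling we may suppose that $\Gamma\subset\{|x|<1\}$. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. All tensors are written in the Cartesian coordinates $(t,x)$. We set
\[
g=\eta+\eps h,\qquad \rho=\eps\varrho,\qquad U=(\log\varrho,u^1,u^2,u^3),\qquad \ell=1/\kappa,\qquad \Box_g=g^{\alpha\beta}\partial_\alpha\partial_\beta .
\]
The wave coordinate condition is $H=0$, where $H_\mu=g^{\alpha\beta}(\partial_\alpha h_{\beta\mu}-\frac12\partial_\mu h_{\alpha\beta})$. The \emph{reduced system} (see \cite{CB}) is
\begin{align}\label{red}
\begin{cases}
\cE:=\Box_gh-\eps Q(g)(\partial h,\partial h)+2S(g,U)=0,\\
\partial_tU+M^i(g,u)\partial_iU=N(g,u)\,\partial g.
\end{cases}
\end{align}
Here $Q(g)$ is a quadratic form and $S=(1+\kappa)\varrho\,u\otimes u+\frac12(1-\kappa)\varrho\,g$. The second equation is $\dv\mathbf T=0$. It is symmetrizable hyperbolic, its characteristic cone lies strictly inside the light cone, and its coefficients do not depend on $\varrho$. For arbitrary $(h,U)$ one has $\eps^{-1}\Ric-S=-\frac12\cE+\nabla_{(\mu}H_{\nu)}$, so the Bianchi identity gives
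\begin{align}\label{bianchi}
\nabla^\alpha\nabla_\alpha H+\Ric\cdot H=\dv\big(\cE-\tfrac12(\tr_g\cE)g\big)-2\dv(\eps^{-1}\mathbf T).
\end{align}
If a solution of \eqref{red} satisfies $H=0$ and the constraint equations at $t=0$, then also $\partial_tH=0$ there. We use freely the classical local theory of quasilinear hyperbolic systems \cite[Chapter 16]{Ta}.

A function $\varphi$ with timelike gradient defines an irrotational fluid through $d\varphi=\varrho^{1/(\ell+1)}u^\flat$. For such a fluid
\begin{align}\label{pot}
\dv(\eps^{-1}\mathbf T)=(1+\kappa)\varrho^{\frac{\ell-1}{\ell+1}}\,\cF\,d\varphi,\qquad \cF:=\big(g^{\mu\nu}-(\ell-1)u^\mu u^\nu\big)\nabla_\mu\nabla_\nu\varphi .
\end{align}

\subsection{Background on the planar implosion}
In the rest of this section we work in flat $\R^{1+2}$, with coordinates $(t,y)$ and $r=|y|$. Consider a radial flow whose density is homogeneous of degree $-a$ and whose inward velocity $v$ depends only on $Z=-r/t$. With $m=a/(1+\kappa)$, the Euler equations reduce to
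\begin{align}\label{ode}
\Delta_Z\,v'=\Delta_v,\qquad
\begin{aligned}
\Delta_Z&=Z\big[(1-Zv)^2-\ell(Z-v)^2\big],\\
\Delta_v&=(1-v^2)\big[m(1-v^2)Z-v(1-vZ)\big],
\end{aligned}
\end{align}
and a quadrature for the density. The next statement is the case $d=2$ of \cite[Theorems 1.1 and 2.2, Proposition 3.1]{SWZ1}. The ratio $\vartheta$ is called $R$ there; for its range see the first remark after Theorem 1.1 of that paper.

\begin{theorem}[Shao--Wei--Zhang]\label{swz}
For every $\ell>1$ there are $a>0$ with $m(1+\sqrt\kappa)<1$ and a flow of this form which is smooth for $t<0$, with positive density and $|v|<1$. As $t\to0^-$ with $r>0$ fixed, $r^a\varrho$ tends to a positive constant and $v$ tends to some $v_\infty\in(-1,1)$. The function $\Delta_Z(Z,v(Z))$ has a single positive zero $Z_1$, and $Z_1<1$. The point $(Z_1,v(Z_1))$ is a nondegenerate node of the vector field $(\Delta_Z,\Delta_v)$, whose eigenvalues have ratio $\vartheta\in(3,4)$.
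\end{theorem}

We denote this flow by $U_0$ and its density by $\varrho_0$, normalized by $\varrho_0(0,r)=r^{-a}$. We need two consequences.

First, \emph{the zero $Z_1$ is simple}. Indeed, differentiating \eqref{ode} at $Z_1$ shows that $(1,v'(Z_1))$ is an eigenvector at the node, with eigenvalue $\frac{d}{dZ}\Delta_Z(Z,v(Z))$.

Second, \emph{$a<1/2$}. Put $\mu=m/(1-m)$. At the node $v=\sqrt\kappa\,\mu$, and computing the trace and the determinant gives, as in \cite[(4.13)]{SWZ1},
\[
\frac{(\vartheta+1)^2}{\vartheta}=\frac{(3+(2-\kappa)\mu)^2}{2(1-\kappa\mu^2)}.
\]
The right side increases with $\mu$. If $a\ge1/2$, then $\mu\ge1/(1+2\kappa)$ and the right side is at least
\[
\frac{25(1+\kappa)^2}{2(1+3\kappa+4\kappa^2)}\ge\frac{25}4,
\]
which contradicts $\vartheta\in(3,4)$. We can therefore fix
\begin{align}\label{bs}
a<b<\tfrac12,\qquad \tfrac52<s<3-b.
\end{align}

\subsection{Continuation to the future light cone}
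In the variable $\zeta=t/r$, equation \eqref{ode} reads
\begin{align}\label{ode2}
\frac{dv}{d\zeta}=-\frac{(1-v^2)\big[m(1-v^2)+v(\zeta+v)\big]}{\ell(1+\zeta v)^2-(\zeta+v)^2}.
\end{align}
The denominator is, up to a nonzero factor, the determinant of the linear system for the $\zeta$-derivatives of $v$ and $\log(r^a\varrho)$. It is positive when $|\zeta|\le1$ and $|v|<1$. Hence $U_0$ is smooth on
\[
\mathbb H=\{(t,y):t\le0\}\setminus\{0\}.
\]
The form $\varrho_0^{1/(\ell+1)}u_0^\flat$ is closed, by the radial momentum equation. So $U_0$ has a potential $\varphi_0\in C^\infty(\mathbb H)$, homogeneous of degree $1-\beta$, where $\beta=a/(\ell+1)$.

The next lemma is the only place where we use $\kappa\le1/3$.

\begin{lemma}\label{cone}
Let $\ell\ge3$ and $0\le m\le1$. Every solution of \eqref{ode2} with $|v(0)|<1$ extends smoothly, with $|v|<1$, to a neighborhood of $[0,1]$.
\end{lemma}
\begin{proof}
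The lines $v=\pm1$ are invariant, so the solution exists on $[0,1)$. Put $\xi=\artanh\zeta$, $\omega=\xi+\artanh v$ and $W=\tanh\omega$. Then
\[
\frac{d}{d\xi}\artanh v=-\frac{m(1-W^2)+W(W-\zeta)}{\ell-W^2},\qquad
\frac{d\omega}{d\xi}=\frac{(\ell-3)+(2-m)(1-W^2)+(1+\zeta W)}{\ell-W^2}.
\]
The second expression is at least $(1-W^2)/\ell$, so $\omega\to\infty$ as $\xi\to\infty$. The first is $O(e^{-2\omega}+e^{-2\xi})$ and thus tends to zero. It follows that $\omega\ge\xi/2$ for large $\xi$, and that the first expression is integrable. Therefore $v$ has a limit in $(-1,1)$ at $\zeta=1$, where \eqref{ode2} is regular.
\end{proof}

\section{The corrections along the curve}\label{secCorr}
Let $\gamma(\sigma)$ parametrize $\Gamma$ by arclength, and let $e_1,e_2$ be a smooth periodic orthonormal frame of the normal bundle. In the coordinates $x=\gamma(\sigma)+y^1e_1+y^2e_2$ we have $r=|y|$ and
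\begin{align}\label{tube}
\partial_{x^i}=e_1^i\partial_{y^1}+e_2^i\partial_{y^2}+\frac{(\gamma')^i}{1-\mathrm k(\sigma)\cdot y}\Big(\partial_\sigma-\tau(\sigma)(y^1\partial_{y^2}-y^2\partial_{y^1})\Big),
\end{align}
with smooth periodic $\mathrm k$ and $\tau$. We write $\mathring\partial_i$ for the sum of the first two terms, $\mathring\partial_0=\partial_t$, and $\Box_0=-\partial_t^2+\Delta_y$. We regard $\varphi_0$ and $U_0$ as functions near $\Gamma$, with the velocity lying in the normal planes.

Let $\cP_\lambda$ be the space of finite sums of terms
\[
c(\sigma,\eps)\,f(t,y)\,(\log R)^j,\qquad j\ge0,
\]
where $c$ is smooth on $\Gamma\times[0,1]$, and $f\in C^\infty(\mathbb H)$ is homogeneous of degree $\lambda$ and has finitely many Fourier modes in the polar angle $\theta$ of $y$. Then $\cP_\lambda\cP_{\lambda'}\subset\cP_{\lambda+\lambda'}$, and $\mathring\partial$ lowers the degree by one. After Taylor expansion in $y$, the last term of \eqref{tube} does not lower the degree.

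\subsection{The model operators}
Let $P$ be the linearization at $\varphi_0$ of $\cF$ in flat $\R^{1+2}$. It is a wave operator for the acoustic metric of $U_0$. It is rotation invariant and homogeneous of degree $-2$, and its coefficients are smooth on $\mathbb H$.

\begin{lemma}\label{surj}
For every $\lambda\in\R$, the operators $P$ and $\Box_0$ map $\cP_\lambda$ onto $\cP_{\lambda-2}$.
\end{lemma}
\begin{proof}
We treat $P$. Let $f\in C^\infty(\mathbb H)$ be homogeneous of degree zero and lie in the Fourier mode $n$. We will solve
\begin{align}\label{mer}
P\phi_z=R^{z-2}f
\end{align}
with $\phi_z$ homogeneous of degree $z$ and meromorphic in $z\in\mathbb C$, with values in $C^\infty(\mathbb H)$. The coefficient of $(z-\lambda)^j$ in the Laurent series of $\phi_z$ then belongs to $\cP_\lambda$, and $P$ maps it to $R^{\lambda-2}(\log R)^jf/j!$. Taking real parts gives the lemma.

For $\phi_z=|t|^ze^{in\theta}\psi(Z)$, equation \eqref{mer} becomes
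\[
A(Z)\psi''+B(Z,z)\psi'+D(Z,z)\psi=F(Z,z),\qquad A=\frac{(1-Zv)^2-\ell(Z-v)^2}{1-v^2},
\]
where $B,D$ are polynomial and $F$ is entire in $z$.

\underline{First step: the axis.} Near $Z=0$ the left side, divided by $A$, has the form $\psi''+Z^{-1}\psi'-n^2Z^{-2}\psi+O(Z)\psi'+O(1)\psi$, and $F=O(Z^{|n|})$. Volterra iteration gives a homogeneous solution $\psi_0\sim Z^{|n|}$ and a particular solution of size $O(Z^{|n|+2})$. Both are entire in $z$ and extend to $(0,Z_1)$. Multiplied by $e^{in\theta}$, they are bounded solutions of an elliptic equation with smooth coefficients in a punctured disc. Hence they are smooth at the origin.

\underline{Second step: the sound cone.} Since $A$ has a simple zero at $Z_1$, the equation there takes the form
\[
(Z-Z_1)\psi''+\tilde B\psi'+\tilde D\psi=\tilde F .
\]
The coefficient of $z$ in $B$ is a nonzero multiple of the acoustic inner product of $dt$ and $dZ$. At $Z_1$ these covectors are timelike and null respectively. So $\tilde B(Z_1,z)$ is a nonconstant affine function of $z$.

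The Taylor coefficient of $\psi$ of order $k+1$ is obtained from the previous ones after division by $(k+1)(k+\tilde B(Z_1,z))$. Given $\psi(Z_1)$, all Taylor coefficients are therefore meromorphic in $z$. Subtract the Taylor polynomial of a degree $k$ with $k+\operatorname{Re}\tilde B(Z_1,z)>1$. The remainder is the unique $O(|Z-Z_1|^{k+1})$ solution of a Volterra equation on each side of $Z_1$. By uniqueness the resulting solution does not depend on $k$, so it is smooth. We obtain a smooth particular solution and a smooth homogeneous solution $\psi_1$ with $\psi_1(Z_1)=1$. Both are meromorphic in $z$ and extend to $(0,\infty)$. In the variable $t/r$ the equation is regular at $t=0$, because $dt$ is not characteristic. Thus the corresponding functions of $(t,y)$ are smooth up to $t=0$.

\underline{Third step: matching.} The two families can be matched meromorphically unless the Wronskian of $\psi_0$ and $\psi_1$ vanishes for all $z$. In that case $P\phi=0$ would have nonzero smooth homogeneous solutions with $\operatorname{Re}z$ arbitrarily negative. Their energy in $\{|y|\le2|t|\}$ is a positive multiple of $|t|^{2\operatorname{Re}z}$. But this cone has spacelike boundary, and the energy inequality $E'\le CE/|t|$ gives $E\lesssim|t|^{-C}$ with $C$ independent of $z$. This is a contradiction.

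The proof for $\Box_0$ is the same, with $A=1-Z^2$ and $Z_1=1$.
\end{proof}

\begin{lemma}\label{gauge}
Let $\lambda>0$, and let $Y_\nu\in\cP_\lambda$ satisfy $\Box_0Y_\nu=0$ for $0\le\nu\le3$. There is a symmetric tensor $k$ with components in $\cP_{\lambda+1}$ such that $\Box_0k=0$ and $\mathring\partial^\mu\bar k_{\mu\nu}=-Y_\nu$, where $\bar k=k-\frac12(\tr_\eta k)\eta$.
\end{lemma}
\begin{proof}
The Cauchy data of $Y_\nu$ at $t=-1$ are smooth, so $Y_\nu$ is smooth at the origin. Along rays it equals $R^\lambda$ times a polynomial in $\log R$. Comparing with its Taylor series, we see that $Y_\nu=0$ if $\lambda\notin\mathbb N$. Otherwise $Y_\nu$ is a homogeneous polynomial in $(t,y)$.

For a homogeneous polynomial $f$ with $\Box_0f=0$, put $If=\int_0^tf\,dt'+f_1(y)$. Here $f_1$ is a homogeneous polynomial, chosen linearly in $f$, with $\Delta f_1=\partial_tf(0,\cdot)$. Then $\partial_tIf=f$ and $\Box_0If=0$. It now suffices to take
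\[
\bar k_{ij}=0,\qquad \bar k_{0i}=IY_i,\qquad \bar k_{00}=I\big(Y_0+\mathring\partial_i\bar k_{0i}\big).\qedhere
\]
\end{proof}

\subsection{An approximation of infinite order}
We call a function \emph{flat} if it and all its derivatives, including those in $\eps$, are $O(R^k)$ for every $k$. A flat function extends smoothly by zero to $\Gamma$.

\begin{proposition}\label{approx}
There are $R_0>0$ and functions $(h_*,U_*)$, smooth for $t\le0$, $0<R<R_0$ and small $\eps\ge0$, for which $H$ and the errors in both equations of \eqref{red} are flat. They satisfy
\begin{align}\label{star}
|\partial^\alpha h_*|\le C_\alpha R^{2-b-|\alpha|},\qquad |\partial^\alpha(U_*-U_0)|\le C_\alpha R^{1/2-|\alpha|}.
\end{align}
\end{proposition}
\begin{proof}
We use formal sums of elements of the spaces $\cP_\lambda$, with finitely many degrees below any given number. We look for $h$ with degrees at least $2-a$, and for $\varphi$ such that $\varphi-\varphi_0$ has degrees at least $2-\beta$. The inverse metric expands around $\eta$. Powers of $-g^{-1}(d\varphi,d\varphi)$ expand around their leading term, which is positive and radial. Hence $\cF$, $\cE$ and $H$ are formal sums of the same kind. We say that their terms of respective degrees
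\[
-1-\beta+q,\qquad -a+q,\qquad 1-a+q
\]
have \emph{order} $q$.

We start from $(h,\varphi)=(0,\varphi_0)$. The only error of order less than one is the term of order zero in $\cE$. Suppose that $q$ is the lowest order present. We remove it in three steps.
\begin{enumerate}
\item By Lemma \ref{surj} for $P$, add to $\varphi$ an element of $\cP_{1-\beta+q}$ that cancels the term of order $q$ in $\cF$. This step is void if $q=0$. It may change $\cE$ at order $q$.
\item By Lemma \ref{surj} for $\Box_0$, add to $h$ an element of $\cP_{2-a+q}$ that cancels the term of order $q$ in $\cE$. This may change $H$ at order $q$.
\item By \eqref{pot}, the right side of \eqref{bianchi} now contains only degrees greater than $-1-a+q$. So the term $Y$ of order $q$ in $H$ satisfies $\Box_0Y=0$. Add to $h$ the tensor $k$ of Lemma \ref{gauge}. This cancels $Y$ and does not change $\cE$ at order $q$.
\end{enumerate}
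All other effects of these corrections have order at least $q+1$. Indeed, replacing $\mathring\partial$ by $\partial-\mathring\partial$ raises the order by at least one, and so does a factor coming from $\varphi-\varphi_0$. A factor coming from $g-\eta$ raises it by at least $2-a>1$. Only finitely many steps are therefore needed in each bounded interval of orders, and we obtain a formal solution of $\cF=\cE=H=0$.

We sum the two series as in Borel's lemma, multiplying the $j$-th term by $\chi(R/R_j)$ with $R_j\to0$ fast enough. The sums $h_*,\varphi_*$ have the given expansions, together with all derivatives. Let $U_*$ be the fluid defined by $\varphi_*$. The errors are flat, and \eqref{star} holds because the logarithms are absorbed by the losses $b-a$ and $1/2$.
\end{proof}

\section{The gluing at the singular time}\label{secGlue}
We now construct Cauchy data on $\{t=0\}\setminus\Gamma$. There are three parameters, fixed in the following order: a large $L_1$ depending on $L$, a small $\delta$, and finally $\eps$.

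\subsection{The choice of the outer flow $U_\delta$}
For $0\le\varsigma\le1$, consider the planar self-similar flow with $\varrho=r^{-\varsigma a}$ and $v=\varsigma v_\infty$ at $t=0$. We write it as
\[
\log\varrho=-\varsigma a\log r+l(t/r;\varsigma),\qquad v=v(t/r;\varsigma).
\]
For $\varsigma=1$ it continues $U_0$, and for $\varsigma=0$ it is a uniform fluid at rest. By Lemma \ref{cone} and compactness, there is $\nu\in(0,1/4)$ such that $l$ and $v$ are smooth on $[0,1+4\nu]\times[0,1]$, with $|v|<1$. For $g$ near $\eta$ and velocities near the range of $v$, the characteristic speeds of the fluid are bounded by some $c_0<1$. We decrease $\nu$ so that
\begin{align}\label{speed}
c_0(1+3\nu)<1.
\end{align}
We also modify $l$ and $v$ for $t/r>1+3\nu$, without enlarging their range, so that they are smooth for all $t/r\ge0$ and independent of $t/r$ when $t/r\ge2$.

Let $F>0$ be a smooth radial function on $\R^3$, equal to $1$ for $|x|\le1$ and to $|x|^{-4}$ for $|x|\ge2$. Put
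\[
\varsigma(r)=\chi\big(3+\delta\log(r/\delta)\big),\qquad \delta_1=\delta e^{-2/\delta}.
\]
Then $\varsigma=1$ for $r\le\delta_1$, $\varsigma=0$ for $r\ge\delta$, and $(r\partial_r)^k\varsigma=O(\delta)$ for $k\ge1$. Define $\Lambda$ by $r\Lambda'=-a\varsigma(r)$, with $\Lambda=-a\log r$ for $r\le\delta_1$. Let $U_\delta$ be the state with
\[
\log\varrho=\Lambda(r)+l(t/r;\varsigma(r))+\log F(x/L_1),\qquad \text{velocity }-v(t/r;\varsigma(r))\nabla r .
\]
It is smooth for $t\ge0$, $r>0$, since its dependence on $r$ is confined to a thin tube. In the region $|x|\le L_1$, $0\le t\le(1+3\nu)r$ we have
\begin{align}\label{Udelta}
|\partial^\alpha\partial U_\delta|\le C_\alpha r^{-1-|\alpha|},\qquad
\big|\partial^\alpha\big(\partial_tU_\delta+M^i(\eta,u_\delta)\partial_iU_\delta\big)\big|\le C_\alpha\delta\,r^{-1-|\alpha|},
\end{align}
with $C_\alpha$ independent of $\delta$. Indeed, the error vanishes for $r\ge\delta$. For $r\le\delta$ each of its terms contains either a derivative of $\varsigma$, or the curvature of $\Gamma$, which gains a factor $r$.

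By local existence and scaling, the flow in Minkowski space that starts at rest with density proportional to $F(x/L_1)$ is smooth for $|t|\le c(L_1+|x|)$, with scale invariant bounds. We fix $L_1\ge10L$ such that $cL_1\ge L$.

\subsection{The constraint equations}
Let $d=(h_{\mu\nu},\partial_th_{ij})|_{t=0}$. The constraint equations read
\begin{align}\label{constr}
\cC_\eps(d)=\cT(g,U).
\end{align}
Here $\cC_\eps(d)$ is $\eps^{-1}$ times the pair of Hamiltonian and momentum constraint expressions; it is smooth down to $\eps=0$. The pair $\cT=(\mathfrak e,\mathfrak j)$ consists of the energy and momentum densities of $\eps^{-1}\mathbf T$. If the fluid has speed $V$ relative to the slice, then
\[
\mathfrak e=\varrho\,\frac{1+\kappa V^2}{1-V^2},\qquad \frac{|\mathfrak j|}{\mathfrak e}=\frac{(1+\kappa)V}{1+\kappa V^2}.
\]
So $U\mapsto\cT(g,U)$ is a diffeomorphism onto the cone $\{\mathfrak e>|\mathfrak j|\}$, and it is linear in $\varrho$. As is classical, \eqref{constr} can then be solved algebraically for $U$ whenever $\cC_\eps(d)$ lies in this cone.

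We also use the following fact \cite{De,MOT}. \emph{Let $\Omega\subset\R^3$ be open and connected. If $f\in C_c^\infty(\Omega)$ is orthogonal to the affine functions, and $X\in C^\infty_c(\Omega;\R^3)$ is orthogonal to the Euclidean Killing fields, then there are symmetric tensors $A,B\in C_c^\infty(\Omega)$ with}
\begin{align}\label{bog}
\partial_i\partial_jA_{ij}=f,\qquad \partial_iB_{ij}=X_j .
\end{align}
The general case follows from that of a ball by moving the moments along chains of overlapping balls.

\begin{proposition}\label{data}
For small $\delta$ there are data $(h,\partial_th,U)$ on $\{t=0\}\setminus\Gamma$, smooth in $x$ and in $\eps\in[0,\eps_0(\delta)]$, with the following properties.
\begin{itemize}
\item[(a)] They satisfy \eqref{constr} and $H=0$.
\item[(b)] Near $\Gamma$ they differ from the data of $(h_*,U_*)$ by flat functions.
\item[(c)] $r^{|\alpha|}|\partial^\alpha(U-U_\delta)|\le C\delta$ for $|\alpha|\le3$, with $C$ independent of $\delta$.
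\item[(d)] For $|x|\ge2$ and all $\alpha$,
\[
|\partial^\alpha h|+|x||\partial^\alpha\partial_th|\lesssim|x|^{-1-|\alpha|},\qquad |\partial^\alpha(U-U_\delta)|\lesssim\eps|x|^{-|\alpha|}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Let $d_*$ be the data of $\chi(4r/R_0)h_*$. At $\eps=0$ put $D=\cT(\eta,U_\delta)-\cC_0(d_*)$. By Proposition \ref{approx},
\[
|\partial^\alpha D|\le C_\alpha r^{1/2-a-|\alpha|}\qquad\text{for }r\le\delta_1.
\]
For large $|x|$, $D$ is a multiple of $(|x|^{-4},0)$. We claim that
\begin{align}\label{lin}
\cC_0(d^\sharp)=\big(1-\chi(2r/\delta_1)\big)D
\end{align}
has a smooth solution that vanishes near $\Gamma$ and decays as in (d).

Take $h^\sharp_{0\mu}=0$. Up to constant factors, \eqref{lin} then has the form \eqref{bog}, with $A=h^\sharp-(\tr h^\sharp)\mathrm{Id}$ and $B=\partial_th^\sharp-(\tr\partial_th^\sharp)\mathrm{Id}$. On $\R^3$ it is solved, with the required decay, by
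\[
A=(\Delta^{-1}f)\,\mathrm{Id},\qquad B_{ij}=\Delta^{-1}(\partial_iX_j+\partial_jX_i-\delta_{ij}\dv X).
\]
Multiply this solution by $1-\chi(8r/\delta_1)$. The resulting error is compactly supported in the connected set $\R^3\setminus\Gamma$. It is the image under \eqref{bog} of compactly supported tensors on $\R^3$, so it satisfies the orthogonality conditions. The fact quoted above removes it, and the claim follows.

Let $d=d_*+d^\sharp$, where $d_*$ again depends on $\eps$. In a tube $r\le\delta_2\le\delta_1$ where $d^\sharp=0$, the difference $\cC_\eps(d)-\cT(g,U_*)$ is flat. Outside this tube,
\[
\cC_\eps(d)=\cT(\eta,U_\delta)-\chi(2r/\delta_1)D+O(\eps\langle x\rangle^{-4}),
\]
with the corresponding bounds on derivatives. Relative to the first term, the second is $O(\delta_1^{1/2})=O(\delta)$ and the third is $O(\eps)$. Hence \eqref{constr} defines $U$, and $U$ satisfies (b), (c) and (d) for small $\eps$.

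Finally, $H=0$ is an invertible linear system for $\partial_th_{0\mu}$. Its solution satisfies (d), and it satisfies (b) because $H$ is flat for $h_*$.
\end{proof}

\noindent\underline{The far region:} On $\{|x|\ge2+2|t|,\ |t|\le L\}$ these data launch a smooth solution of \eqref{red} with
\begin{align}\label{far}
|\partial^\alpha(g-\eta)|\lesssim\eps|x|^{-1-|\alpha|},\qquad |\partial^\alpha\varrho|\lesssim|x|^{-4-|\alpha|}.
\end{align}
To see this, rescale each dyadic annulus to unit size. By (d), the rescaled data of $g-\eta$ are $O(\eps/|x|)$ in every $C^k$, and the rescaled source $\eps|x|^2S$ is $O(\eps/|x|^2)$. The fluid data are within $O(\eps)$ of those of the flow used to choose $L_1$. The claim follows from Cauchy stability.

\section{The inner theory}\label{secInner}
We next solve backward from $t=0$. The point is that the singularity of the data disappears for $t<0$.

\begin{proposition}\label{back}
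There is $T>0$, independent of $\eps$, such that the data of Proposition \ref{data} are attained by a smooth solution of \eqref{EE} on $([-T,0]\times\R^3)\setminus\Gamma$. Near $\Gamma$, all derivatives of $(h-h_*,U-U_*)$ are $O(R^k)$ for every $k$, uniformly in $\eps$.
\end{proposition}
\begin{proof}
\underline{First step: an error that vanishes at $t=0$.} The system \eqref{red} determines all time derivatives of a solution at $t=0$ from its data. The derivatives of $(h_*,U_*)$ grow at most polynomially in $1/R$, and its errors are flat. By induction, these time derivatives differ from those of $(h_*,U_*)$ by flat functions.

By Borel's lemma there is a smooth function with these differences as its Taylor coefficients in $t$, and it is flat. Adding it to $(h_*,U_*)$, we obtain $(h_1,U_1)$, which attains the data. Its error in \eqref{red} is smooth across $\Gamma$ and vanishes to infinite order on $\{t=0\}$. In a fixed tube $r\le R_1$ this error is therefore $O(|t|^k)$ for every $k$, with all derivatives.

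\underline{Second step: the remainder.} Write \eqref{red} as a symmetric hyperbolic system for $V=(h,\partial h,U)$, and put $V=V_1+z$. After cutting off the error outside $r\le R_1/2$, we have to solve
\[
\mathcal A^\mu(V_1+z)\partial_\mu z=\mathcal B(t,x,z)z+e,\qquad \partial^\alpha e=O(|t|^k)\quad\text{for all }\alpha,k.
\]
For $|t|\ll R_1$ the support of $z$ stays inside the tube. We have $|\partial^\alpha V_1|\lesssim|t|^{-|\alpha|}$ for $|\alpha|\ge1$, and $\varrho_1\lesssim|t|^{-a}$. Since $\mathcal A^\mu$ does not depend on $\varrho$, it follows that
\[
|\partial^\alpha\partial_z^{\alpha'}\mathcal A^\mu|+|t|\,|\partial^\alpha\partial_z^{\alpha'}\mathcal B|\lesssim|t|^{-|\alpha|}\qquad\text{for }|z|\le1.
\]
Let $E_n^2=\sum_{|\alpha|\le n}|t|^{2|\alpha|}\int\mathcal A^0\partial_x^\alpha z\cdot\partial_x^\alpha z\,dx$. As long as $|z|+|t||\nabla z|\le1$, Moser's inequalities in the variable $x/|t|$ give
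\[
|E_n'|\le\frac{C_n}{|t|}E_n+C_{n,k}|t|^k .
\]
Solve backward with $z=0$ at $t=-1/j$. For $k\ge C_n$ we get $E_n\le C_{n,k}|t|^{k+1}$, uniformly in $j$. Since $|z|+|t||\nabla z|\lesssim|t|^{-3/2}E_3$, the bootstrap closes on $[-T,-1/j]$, with $T$ independent of $j$ and $\eps$. A subsequence converges to a solution $z$ all of whose derivatives are $O(|t|^k)$ for every $k$.

Away from $\Gamma$ we use ordinary local existence and \eqref{far}. After decreasing $T$, the solutions agree on their overlaps by finite speed of propagation.

\underline{Third step: the gauge.} By \eqref{bianchi}, $H$ solves a homogeneous wave equation. Its Cauchy data vanish on $\{t=0\}\setminus\Gamma$, and its derivatives are $O(R^k)$ near $\Gamma$. Thus $H$ and $\partial H$ are $O(|t|^k)$ on bounded sets, for every $k$. The energy of $H$ in a truncated cone grows, backward in time, at a rate of at most $CE/|t|$. Hence $H=0$.
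\end{proof}

\section{The outer theory}\label{secOuter}
For $t>0$ we estimate the metric in $H^s$, with $s$ as in \eqref{bs}. The fluid equation contains $\partial g$, so a direct energy estimate controls the fluid only in $H^{s-1}$, which does not give a Lipschitz bound. The following lemma recovers the missing derivative.

\begin{lemma}\label{gain}
Let $B\Subset B'$ be balls in $\R^3$, and let $T_1\le2$. Let $g$ be a smooth metric on $[0,T_1]\times B'$, and let $w$ be a smooth solution, supported in $B$, of
\[
\partial_tw+M^i(t,x,g,w)\partial_iw=f:=f_0(t,x,g,w)+N(t,x,g,w)\,\partial g .
\]
Assume that, for $(g,w)$ near $(\eta,0)$, the coefficients and a uniformly positive symmetrizer lie in a bounded subset of $C^\infty$. Assume also that the eigenvalues of $M^i\xi_i$ have modulus at most $c_0|\xi|$, with $c_0<1$. With all norms taken on $B'$, set
\begin{align*}
\delta'={}&\sup_t\big(\|g-\eta\|_{H^s}+\|\partial_tg\|_{H^{s-1}}+\|\Box_gg\|_{H^{s-1}}+\|\partial_t\Box_gg\|_{H^{s-2}}\big)\\
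&+\|w(0)\|_{H^s}+\|f_0(\cdot,\cdot,\eta,0)\|_{C^3}.
\end{align*}
If $\delta'$ is small, then $\|w\|_{H^s}+\|\partial_tw\|_{H^{s-1}}\le C\delta'$ on $[0,T_1]$.
\end{lemma}
\begin{proof}
By continuity we may assume that $X=\|w\|_{H^s}$ is small. Since $s-1>3/2$, the space $H^{s-1}$ is an algebra and $H^{s-1}\cdot H^{s-2}\subset H^{s-2}$. Expressing time derivatives through the equations, we find
\[
\|\partial^2g\|_{H^{s-2}}\lesssim\delta',\qquad \|\partial w\|_{H^{s-1}}+\|\partial^2w\|_{H^{s-2}}\lesssim X+\delta'.
\]
The function $Y=\Box_gw$ satisfies
\[
(\partial_t+M^i\partial_i)Y=\Box_gf+(\partial_tg^{\alpha\beta}+M^i\partial_ig^{\alpha\beta})\partial_\alpha\partial_\beta w-2g^{\alpha\beta}\partial_\alpha M^i\,\partial_\beta\partial_iw-(\Box_gM^i)\partial_iw .
\]
The only term with three derivatives of $g$ is
\[
N\Box_g\partial g=N\big(\partial\Box_gg-\partial g^{\alpha\beta}\partial_\alpha\partial_\beta g\big).
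\]
The product rule therefore bounds the whole right side by $C(X+\delta')$ in $H^{s-2}$. The coefficients and the symmetrizer are Lipschitz, so the linear evolution is bounded on $L^2$ and $H^1$, and by interpolation on $H^{s-2}$. Together with the $L^2$ estimate for $w$, this gives
\begin{align}\label{Y}
\|Y(t)\|_{H^{s-2}}+\|w(t)\|_{L^2}\lesssim\delta'+\int_0^tX\,dt'.
\end{align}
On the other hand, eliminating the time derivatives of $w$ from $Y$ yields
\[
Y=\big(g^{00}M^iM^j-2g^{0i}M^j+g^{ij}\big)\partial_i\partial_jw+e,\qquad \|e\|_{H^{s-2}}\lesssim\|w\|_{H^{s-1}}+\delta'.
\]
At $(g,w)=(\eta,0)$ this operator has smooth coefficients and, up to sign, the symbol $|\xi|^2-(M^i\xi_i)^2$. It is elliptic because $c_0<1$. The actual coefficients differ from these by $O(X+\delta')$ in $H^s$, and this difference can be absorbed. The elliptic estimate and interpolation give
\[
X\lesssim\|Y\|_{H^{s-2}}+\|w\|_{L^2}+\delta'.
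\]
We conclude by \eqref{Y} and Gronwall's inequality.
\end{proof}

\begin{proposition}\label{forward}
If $\delta$ and then $\eps$ are small enough, there is a $C^1$ metric $g$ on $[0,L)\times\R^3$ that attains the data of Proposition \ref{data} and satisfies \eqref{small}. The complement of $J^+(\Gamma)$ lies in $\{t\le(1+\nu)r\}$. On this complement $g$ is smooth and solves \eqref{EE}, with a smooth fluid $U$ that attains the data and satisfies $|U-U_\delta|\le1$ for $|x|\le6L$.
\end{proposition}
\begin{proof}
\underline{First step: a truncated system.} Choose a cut-off function $\Theta$, smooth away from $\Gamma$ and independent of $\delta$, such that $|\partial^\alpha\Theta|\lesssim r^{-|\alpha|}$ and
\[
\Theta=1\ \text{ on }\{t\le(1+\nu)r,\ |x|\le9L\},\qquad \operatorname{supp}\Theta\subset\{t\le(1+2\nu)r,\ |x|\le10L\}.
\]
For large $j$ put $\Theta_j=(1-\chi(2^{j+1}r))\Theta$. With $U=U_\delta+w$, consider
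\begin{align}\label{trunc}
\begin{cases}
\Box_gh=\eps Q(g)(\partial h,\partial h)-2\Theta_jS(g,U),\\
\partial_tw+\Theta_jM^i(g,u)\partial_iw=\Theta_j\big(N(g,u)\partial g-\partial_tU_\delta-M^i(g,u)\partial_iU_\delta\big).
\end{cases}
\end{align}
The data are those of $(h,\partial_th,U-U_\delta)$, multiplied by $\Theta_j(0,\cdot)$. They are smooth and compactly supported. Where $\Theta_j=1$, this is the system \eqref{red}. Its smooth solution continues as long as $\eps h$ and $w$ stay small and $\partial h$ and $\partial w$ stay bounded.

\underline{Second step: bounds independent of $j$.} By \eqref{speed} we can fix $c>0$ with
\[
(1+2\nu)(1+c)\le1+3\nu,\qquad c+c_0(1+3\nu)<1-3c.
\]
For $x_0\notin\Gamma$ with $|x_0|\le10L$, put $r_0=r(x_0)$ and $\tilde w(t,x)=w(r_0t,x_0+r_0x)$. We write $B_c$ for the ball $|x|<c$. We assume, up to some time not exceeding $L$, that
\begin{align}\label{boot}
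\|h\|_{H^s}+\|\partial_th\|_{H^{s-1}}\le K,\qquad
\sup_{x_0}\big(\|\tilde w\|_{H^s(B_c)}+\|\partial_t\tilde w\|_{H^{s-1}(B_c)}\big)\le c_*.
\end{align}
Here $c_*$ is a fixed constant, so small that $|w|\le1$ and the speed bound $c_0$ holds. We now improve both inequalities.

The shell $r\sim2^{-k}$ is covered by $O(2^k)$ balls of radius $cr_0$, and $\varrho\lesssim2^{ka}$ there. By \eqref{boot}, the piece of $\Theta_jS$ in this shell has $H^n$ norm $O(2^{k(a+n-1)})$ for $n=0,2$, provided $\eps K$ is small. We interpolate and sum over the shells with $r\gtrsim t$, and obtain
\[
\|\Theta_jS(t)\|_{H^{s-1}}\le C_{\delta,L}\,t^{2-a-s}.
\]
This is integrable at $t=0$, since $a+s<3$. The same dyadic argument, with \eqref{star} and $s<3-b$, bounds the data of $h$ in $H^s\times H^{s-1}$ uniformly in $j$. The energy estimate for quasilinear wave equations in $H^s$, $s>5/2$, now gives
\[
\|h\|_{H^s}+\|\partial_th\|_{H^{s-1}}\le C_{\delta,L}\,e^{C\eps KL}.
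\]
We take $K=4C_{\delta,L}$. For small $\eps$ this improves the first inequality.

For the second, rescale the fluid equation around $x_0$. Multiply $\Theta_j$ and the data by a cut-off that equals one on $B_{1-3c}$ and is supported in $B=B_{1-2c}$. We apply Lemma \ref{gain} to this localized equation, with the given metric and $B'=B_{1-c}$. On $B'$ we have $r\sim r_0$, so by \eqref{Udelta} the coefficients are bounded independently of $\delta$, $j$ and $x_0$. By \eqref{Udelta} and Proposition \ref{data}(c), the last two terms in $\delta'$ are $O(\delta)$. The rescaled metric satisfies
\[
\|\tilde g-\eta\|_{H^s(B')}+\|\partial_t\tilde g\|_{H^{s-1}(B')}\lesssim\eps K\big(1+r_0+r_0^{s-3/2}\big).
\]
The first equation of \eqref{trunc} and \eqref{boot} bound the norms of $\Box_{\tilde g}\tilde g$ by $C_{\delta,L}\,\eps$, since the rescaled source has size $\eps r_0^{2-a}$. Thus $\delta'\le C\delta+C_{\delta,L}\,\eps$.

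By Lemma \ref{gain}, the localized solution exists for rescaled times $t\le1+3\nu$ within the bootstrap interval, and it has size $O(\delta')$. By finite speed of propagation it equals $\tilde w$ on $B_c$. At later times $\Theta_j$ vanishes on $B_c$, so $\tilde w$ no longer changes there. Choosing $\delta$ and then $\eps$ small improves the second inequality.

The solutions $(h_j,w_j)$ therefore exist on $[0,L]$ and satisfy \eqref{boot}. For $5L\le|x|\le6L$ they coincide with the solution \eqref{far}, and we replace them by that solution for $|x|\ge6L$.

\underline{Third step: the limit.} On bounded sets, $\partial h_j$ is bounded in $L^\infty_tH^{s-1}$, and $\partial_t\partial h_j$ is bounded in $L_t^\infty L^2$. Hence $\partial h_j$ is uniformly H\"older continuous in $(t,x)$. A subsequence of the metrics $g_j$ converges in $C^1$ to a metric $g$ that satisfies \eqref{small}. For small $\eps$, each point with $t>(1+\nu)r$ is joined to $\Gamma$ by a segment that is timelike for $g$ and for all $g_j$.

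The set $J^+(\Gamma)$ is closed, because uniform limits of causal curves are causal. Let $q$ be a point outside it. Choose $q'$ slightly to the future of $q$, with the same $x$, and also outside $J^+(\Gamma)$. For large $j$, the causal past of $q'$ with respect to $g_j$ does not meet
\[
K_j=\{r\le2^{-j},\ 0\le t\le2^{1-j}\}.
\]
Otherwise the Arzel\`a--Ascoli theorem would give a $g$-causal curve from $\Gamma$ to $q'$. It follows that this past lies in $\{t\le(1+\nu)r,\ r>2^{-j}\}$.

On this past, all solutions with index $k\ge j$ solve \eqref{red} with the same data. They coincide there, by uniqueness in domains of dependence. So near $q$ the sequence is eventually constant, and its limit is a smooth solution of \eqref{red}. Finally $H=0$ on the same set, by \eqref{bianchi} and Proposition \ref{data}(a).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secProof}
\begin{proof}[Proof of Theorem \ref{main}]
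We join the solutions of Propositions \ref{back} and \ref{forward}. They solve the same equations with the same data, so the result is smooth across $\{t=0\}\setminus\Gamma$. By \eqref{star}, $h$ and $\partial h$ extend continuously by zero to $\Gamma$ from $t\le0$. Hence $g$ is $C^1$, and \eqref{small} holds.

\smallskip
\noindent\textbf{Proof of (i) and (ii).} A past directed causal curve that starts in $\cM$ stays in $\cM$, and by \eqref{small} it can be continued until $t=-T$. So this slice is a Cauchy surface. It does not meet $\Gamma$, and the bounds on it follow from Proposition \ref{back} and \eqref{far}. The estimates for $\rho$ follow from \eqref{star} and Proposition \ref{back} when $t\le0$. When $t\ge0$ they follow from $|U-U_\delta|\le1$, since $R\sim r$ in that part of $\cM$. The formula for $\Ric_{\mu\nu}\Ric^{\mu\nu}$ is a consequence of \eqref{EE}.

\smallskip
\noindent\textbf{Proof of (iii).} Let $\Sigma\subset\cM$ be a closed spacelike surface, with mean curvature vector $\vec H$. The function $f=-t+\frac12\langle x\rangle$ has a future directed and uniformly timelike gradient. At a maximum point of $f|_\Sigma$ the vector $\nabla f$ is normal to $\Sigma$, and
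\[
0\ge\Delta_\Sigma f=\tr_\Sigma\nabla^2f+g(\vec H,\nabla f).
\]
Unit vectors orthogonal to $\nabla f$ have bounded components, and their spatial parts have length at least $1/2$. Choose an orthonormal basis $E_1,E_2$ of the tangent plane such that the spatial part of $E_1$ is orthogonal to $x$. Then $\partial^2f(E_1,E_1)\ge c\langle x\rangle^{-1}$ and $\partial^2f(E_2,E_2)\ge0$. By \eqref{small} the Christoffel symbols contribute $O(\eps\langle x\rangle^{-2})$.

For small $\eps$, the expansion $-g(\vec H,\nabla f)$ of $\Sigma$ along $\nabla f$ is therefore positive. Since $\nabla f$ is a positive combination of the two future null normals, one of the two null expansions is positive at this point.

\smallskip
\noindent\textbf{Proof of (iv).} Let a future directed timelike curve in $\cM$ tend to $q\in\partial J^+(\Gamma)$. Then $q\in J^+((0,x_0))$ for some $x_0\in\Gamma$. For Lipschitz metrics, a timelike curve followed by a causal curve can be deformed to a timelike curve with the same endpoints \cite{CG}. So the points $(t,x_0)$ with $t<0$ lie in the chronological past of $q$, and hence in the past of the curve. By (ii) the curvature is unbounded on these points.

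If the curve had an endpoint in the maximal development, they would all lie in the causal past of that endpoint. The part of this past above the initial slice is compact, which is a contradiction. The arrival time follows from $|g-\eta|\le C\eps$.
\end{proof}

\begin{remark}
The construction for $t\le0$ uses $U_\delta$ only at $t=0$, so it does not need Lemma \ref{cone}. Hence (i)--(iii) hold on $([-T,0]\times\R^3)\setminus\Gamma$ for every $0<\kappa<1$.
\end{remark}

\subsection{The case of several curves}\label{secMulti}
If $\Gamma$ has several components, we apply Proposition \ref{approx} in a tube around each of them. The flow $U_\delta$ is given by the same formula, because it reaches the same constant state at $r=\delta$ in every tube. The set $\R^3\setminus\Gamma$ is still connected, so Proposition \ref{data} is unchanged. No other step uses the connectedness of $\Gamma$.

\begin{thebibliography}{99}
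\bibitem{AT} T. Apostolatos, K. S. Thorne, \emph{Rotation halts cylindrical, relativistic gravitational collapse}, Phys. Rev. D 46 (1992).
\bibitem{BIL} C. Barrab\`es, W. Israel, P. S. Letelier, \emph{Analytic models of nonspherical collapse, cosmic censorship and the hoop conjecture}, Phys. Lett. A 160 (1991).
\bibitem{BGP} F. Bouchut, F. Golse, C. Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoam. 20 (2004).
\bibitem{Ch} J. Chen, \emph{Vorticity blowup in compressible Euler equations in $\R^d$, $d\ge3$}, arXiv:2408.04319.
\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.
\bibitem{C1} D. Christodoulou, \emph{Violation of cosmic censorship in the gravitational collapse of a dust cloud}, Comm. Math. Phys. 93 (1984).
\bibitem{C2} D. Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994).
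\bibitem{CG} P. T. Chru\'sciel, J. D. E. Grant, \emph{On Lorentzian causality with continuous metrics}, Class. Quantum Grav. 29 (2012).
\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.
\bibitem{De} E. Delay, \emph{Smooth compactly supported solutions of some underdetermined elliptic PDE, with gluing applications}, Comm. Partial Differential Equations 37 (2012).
\bibitem{GHJ} Y. Guo, M. Had\v zi\'c, J. Jang, \emph{Naked singularities in the Einstein--Euler system}, Ann. PDE 9 (2023).
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{LLZ} J. Li, T. Li, X.-P. Zhu, \emph{Instability of naked singularities of perfect fluid under $C^{1,\alpha}$ gravitational perturbations}, arXiv:2609.23357.
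\bibitem{MOT} Y. Mao, S.-J. Oh, Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022).
\bibitem{NM} K. Nakao, Y. Morisawa, \emph{High-speed cylindrical collapse of perfect fluid}, arXiv:gr-qc/0409042.
\bibitem{OP} A. Ori, T. Piran, \emph{Naked singularities and other features of self-similar general-relativistic gravitational collapse}, Phys. Rev. D 42 (1990).
\bibitem{Pi} T. Piran, \emph{Cylindrical general relativistic collapse}, Phys. Rev. Lett. 41 (1978).
\bibitem{Ra} P. Rapha\"el, \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. 134 (2006).
\bibitem{RS} I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Naked singularities for the Einstein vacuum equations: the exterior solution}, Ann. of Math. 198 (2023).
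\bibitem{SWZ1} F. Shao, D. Wei, Z. Zhang, \emph{Self-similar imploding solutions of the relativistic Euler equations}, arXiv:2403.11471.
\bibitem{SWZ2} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.
\bibitem{ST} S. L. Shapiro, S. A. Teukolsky, \emph{Formation of naked singularities: the violation of cosmic censorship}, Phys. Rev. Lett. 66 (1991).
\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations III}, 2nd ed., Springer, 2011.
\bibitem{Th} K. S. Thorne, \emph{Nonspherical gravitational collapse: a short review}, in Magic Without Magic: John Archibald Wheeler, Freeman, 1972.
\bibitem{Wa} R. M. Wald, \emph{Gravitational collapse and cosmic censorship}, arXiv:gr-qc/9710068.
\bibitem{WI} R. M. Wald, V. Iyer, \emph{Trapped surfaces in the Schwarzschild geometry and cosmic censorship}, Phys. Rev. D 44 (1991).
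\bibitem{Ya} W. Yang, \emph{Are visible singularities in stellar collapse driven by matter?}, arXiv:2612.43857.
\bibitem{YSM} P. Yodzis, H.-J. Seifert, H. M\"uller zum Hagen, \emph{On the occurrence of naked singularities in general relativity I, II}, Comm. Math. Phys. 34 (1973) and 37 (1974).
\end{thebibliography}
\end{document}
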